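\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amssymb,a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Imm}{\mathrm{Im}}
\newcommand{\Br}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Orderability of complex braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the braid group of an irreducible complex reflection group is left-orderable, except possibly in types $G_{29}$, $G_{33}$ and $G_{34}$. In particular, every Artin group of spherical type is left-orderable. In rank $3$ the proof rests on a result about Hecke algebras: for a well-generated group whose reflections are involutions, the kernel of the map from the braid group to the Hecke algebra is a free group.
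\end{abstract}

\tableofcontents

\section{Introduction}

Let $W<\GL_n(\C)$ be a finite complex reflection group and $X$ the complement of its reflecting hyperplanes. Its braid group $B=\pi_1(X/W)$ and its pure braid group $P=\pi_1(X)$ fit into an exact sequence
$$1\to P\to B\xrightarrow{\ \pi\ } W\to 1 .$$
A recurring question is which properties of the usual braid groups extend to $B$. In the non-real exceptional types the main obstacle is that little is known about $P$. Gobet and Marin meet this obstacle in their study of the Hecke algebras of normalizers \cite[Section 6]{GM}. Marin conjectured that $B$ is linear and that $P$ is residually torsion-free nilpotent, hence orderable \cite{MKR}. He proved the latter property for real reflection groups \cite{M06} and for several other groups \cite{M12}. As far as we know, no orderability property of $P$ was available in types $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$.

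The present paper is concerned with the orderability of $B$ itself. A group is \emph{left-orderable} if it has a total order invariant under left multiplication. The usual braid groups are left-orderable by a theorem of Dehornoy \cite{DEH}, and so are the Artin groups of types $B_n$, $D_n$ and $I_2(m)$. Whether this holds for all Artin groups of spherical type is asked in \cite{MR} and \cite{DDRW}, where the question is reduced to type $E_8$. We are not aware of an answer in the literature. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $W$ be a complex reflection group with no irreducible component of type $G_{29}$, $G_{33}$ or $G_{34}$. Then its braid group is left-orderable.
\end{theorem}

Group algebras of left-orderable groups have no zero divisors and only trivial units, so we get the following consequence.

\begin{corollary}
Every Artin group of spherical type, and every complex braid group of rank at most $3$, is left-orderable. Its group algebra over any field is a domain, whose units are the nonzero scalar multiples of group elements.
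\end{corollary}

The general series and the groups of rank $2$ follow at once from known fibrations. The new cases are the exceptional real groups, together with $G_{24}$, $G_{27}$ and $G_{31}$. For them, we first order $P$. We then map $B$ to a left-orderable group by a morphism which need not be injective, but which detects $W/Z(W)$. In type $E$ we use the usual morphism to a mapping class group, which is not injective by a theorem of Wajnryb \cite{WAJ}. In types $G_{24}$ and $G_{27}$ we use morphisms to the braid groups on $7$ and $6$ strands, which come from the classical resolvents of Klein and of Gerbaldi and Wiman.

In these last two types the order on $P$ comes from the Hecke algebra $H$ of $W$. Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\begin{theorem}\label{theo:introfree}
Let $W$ be an irreducible well-generated complex reflection group of rank $3$ whose reflections have order $2$. Then the kernel of $B\to H^{\times}$ is a free group. Moreover, $P$ is an extension of a residually torsion-free nilpotent group by a free group, and in particular it is locally indicable.
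\end{theorem}

The proof does not distinguish cases, once the dual braid monoid of Bessis \cite{BES} is granted. It is a Morse theory argument on Bestvina's normal form complex \cite{BVN,CMW}, with a height function read off from the reflection representation of $H$. The linear algebra goes back to Brady and Watt \cite{BW}. In type $A_3$ this representation is the Burau representation, whose kernel has long been known to lie in a free subgroup \cite{BIR}. In that type, Witzel and Zaremsky \cite{WZ} used its action on a Euclidean building, and our height function is a measure of distance in that building.

These results fall short of Marin's conjectures: we prove neither linearity nor residual nilpotence for any new group. In the last Section~\ref{sect:remaining} we discuss the three types left out of Theorem~\ref{theo:main}.

\section{General results}

\subsection{Orderable groups}

We use the following standard facts, for which \cite{DDRW} is a general reference.
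\begin{itemize}
\item Left-orderability and local indicability both pass to subgroups, direct products and extensions.
\item Free groups and residually torsion-free nilpotent groups are locally indicable. Locally indicable groups are left-orderable \cite{BH}.
\item The braid group $\Br_k$ on $k$ strands is left-orderable \cite{DEH}. So is the mapping class group, relative to the boundary, of a compact connected oriented surface with nonempty boundary \cite{RW}.
\end{itemize}

The braid group of a product of reflection groups is the product of their braid groups. We therefore assume from now on that $W$ is irreducible. We set $V=\C^n$ and denote by $\mathcal{R}$ the set of reflections of $W$.

\subsection{From the pure braid group to the braid group}

\begin{lemma}\label{lem:lift}
Assume that $P$ is left-orderable, and that there is a morphism $\phi$ from $B$ to a left-orderable group such that $\pi(\Ker\,\phi)\subset Z(W)$. Then $B$ is left-orderable.
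\end{lemma}

\begin{proof}
Let $\alpha$ be a linear form defining a reflecting hyperplane, and let $X_1=\{x\in X\ ;\ \alpha(x)=1\}$. The map $x\mapsto (x/\alpha(x),\alpha(x))$ is a homeomorphism $X\to X_1\times\C^{\times}$. The group $Z(W)$ consists of scalars, so it acts only on the second factor. Therefore
$$\pi^{-1}(Z(W))=\pi_1(X/Z(W))\simeq \pi_1(X_1)\times\Z\simeq P .$$
Its subgroup $\Ker\,\phi$ is thus left-orderable, and $B$ is an extension of the left-orderable group $\phi(B)$ by $\Ker\,\phi$.
\end{proof}

\subsection{Resolvents}

The next lemma is a source of morphisms $\phi$.

\begin{lemma}\label{lem:resolvent}
Assume that the reflections of $W$ have order $2$. Let $\Omega=\{f_1,\dots,f_k\}$ be a $W$-orbit of $k\geq 2$ homogeneous polynomials of degree $d$ on $V$. Assume that $W$ is $2$-transitive on $\Omega$, that every reflection acts as a product of $m$ disjoint transpositions, and that
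$$m\,|\mathcal{R}|=d\binom{k}{2}.$$
Then there is a morphism $\phi:B\to\Br_k$ such that $\pi(\Ker\,\phi)$ acts trivially on $\Omega$.
\end{lemma}

\begin{proof}
By $2$-transitivity, every pair $\{f_i,f_j\}$ is exchanged by the same number of reflections, and this number is $m|\mathcal{R}|/\binom{k}{2}=d$. The nonzero polynomial $f_i-f_j$ vanishes on the hyperplane of each of these reflections, and these $d$ hyperplanes are distinct. Since it has degree $d$, it is a product of linear forms defining them. Hence it has no zero on $X$.

It follows that $(f_1,\dots,f_k)$ maps $X$ to the space of $k$-tuples of distinct complex numbers. This map is equivariant with respect to the morphism $W\to\mathfrak{S}_k$ given by the action on $\Omega$. It therefore induces a morphism $B\to \Br_k$ which lifts $W\to\mathfrak{S}_k$.
\end{proof}

\section{The reflection representation of the Hecke algebra}

In this section we prove Theorem~\ref{theo:introfree}. We assume that $W$ is well-generated, that is, generated by $n$ reflections, and that its reflections have order $2$. The Hecke algebra $H$ of \cite{BMR} is then the quotient of $\Z[u_{s,0}^{\pm1},u_{s,1}^{\pm1}]B$ by the relations $(\sigma-u_{s,0})(\sigma-u_{s,1})=0$, where $\sigma$ is a braided reflection above $s\in\mathcal{R}$. The parameters depend only on the conjugacy class of $s$.

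\subsection{The dual braid monoid}

Let $l(w)$ be the length of $w\in W$ with respect to $\mathcal{R}$. We write $u\leq w$ when $l(u)+l(u^{-1}w)=l(w)$. Let $c$ be a Coxeter element. Then $l(c)=n$ and $1-c$ is invertible on $V$. We denote by $[1,c]$ the set of all $w\leq c$. The following is proved in \cite[Section 8]{BES}.

\begin{theorem}[Bessis]\label{theo:bessis}
Let $B^+$ be the monoid with generators $\mathbf{w}$, for $w\in[1,c]$, and relations $\mathbf{u}\mathbf{v}=\mathbf{w}$ whenever $w=uv$ and $l(w)=l(u)+l(v)$. Then $B^+$ is a Garside monoid with Garside element $\delta=\mathbf{c}$, and its lattice of simple elements is $([1,c],\leq)$. Its group of fractions is $B$. Under this identification $\pi(\mathbf{w})=w$, and the atoms are braided reflections.
\end{theorem}

The function $l$ extends to a morphism $l:B\to\Z$. For $w\in[1,c]$ we set $\bar w=cw^{-1}$. Since $l$ is invariant under conjugation, $w\mapsto \bar w$ is an order-reversing bijection of $[1,c]$.

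We fix a $W$-invariant hermitian product on $V$ and set $M(w)=\Imm(1-w)=(V^w)^{\perp}$. We always have $M(uv)\subset M(u)+M(v)$, and $M(c)=V$. Hence $\dim M(w)=l(w)$ for $w\leq c$. Moreover $M(w)=M(u)\oplus M(v)$ whenever $\mathbf{w}=\mathbf{u}\mathbf{v}$. Finally, we set
$$T=(1-c)^{-1},\qquad E_w=(1-w)T .$$

\begin{lemma}\label{lem:linalg}
Let $t,u,v,w\in[1,c]$.
\begin{enumerate}
\item $E_w$ is the projection onto $M(w)$ along $M(\bar w)$, and $M(\bar w)=(1-c)V^w$.
\item If $\mathbf{w}=\mathbf{u}\mathbf{v}$, then $(1-u)(1-T)(1-v)=0$.
\item If $M(t)\subset M(w)$, then $w-t$ has rank $l(w)-l(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $1-c=(1-w)+(1-\bar w)w$, hence $1=E_w+(1-\bar w)wT$. The two summands take their values in the complementary subspaces $M(w)$ and $M(\bar w)$, so they are the corresponding projections. The kernel of $(1-w)T$ is $(1-c)V^w$. This proves (1).

In the situation of (2) we have $\bar v=\bar w u$ with $l(\bar v)=l(\bar w)+l(u)$, so $M(u)\subset M(\bar v)$. By (1) we get $(1-v)T(1-u)=0$. The adjoint of $T$ is $(1-c^{-1})^{-1}=1-T$, so taking adjoints yields
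$$(1-u^{-1})(1-T)(1-v^{-1})=0 .$$
Multiplying by $u$ on the left and by $v$ on the right gives (2).

If $M(t)\subset M(w)$, then $V^w\subset V^t$. By (1) we have $\Imm\,E_t\subset\Imm\,E_w$ and $\Ker\,E_w\subset\Ker\,E_t$. Hence $E_w-E_t=(t-w)T$ is a projection of rank $l(w)-l(t)$, which proves (3).
\end{proof}

\subsection{An explicit model}

\begin{proposition}\label{prop:rho}
There is a representation $\rho:B\to\GL_n(\C[q^{\pm1}])$ such that
\begin{equation}\label{eq:rho}
\rho(\mathbf{w})=q\,w+(1-q)(1-E_w)\qquad\text{for all } w\in[1,c].
\end{equation}
It satisfies $\rho(\delta)=qc$ and $\det\rho(g)=(-q)^{l(g)}$ for all $g\in B$. It specializes to $\pi$ at $q=1$, and its kernel contains the kernel of $B\to H^{\times}$.
\end{proposition}

\begin{proof}
Let $S=q+(1-q)T$, so that \eqref{eq:rho} reads $\rho(\mathbf{w})=1-(1-w)S$. Assume that $\mathbf{w}=\mathbf{u}\mathbf{v}$. Since $S-1=(q-1)(1-T)$, Lemma~\ref{lem:linalg}(2) gives $(1-u)S(1-v)=(1-u)(1-v)$. Therefore
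$$\rho(\mathbf{u})\rho(\mathbf{v})=1-\big((1-u)+(1-v)-(1-u)(1-v)\big)S=1-(1-uv)S=\rho(\mathbf{w}),$$
and $\rho$ is a representation of $B^+$. We have $E_c=1$, so $\rho(\delta)=qc$ is invertible. All the generators divide $\delta$, hence $\rho$ extends to $B$. The specialization at $q=1$ is clear from \eqref{eq:rho}.

Let $r\leq c$ be a reflection. The image of $\rho(\mathbf{r})-1$ lies in the line spanned by $M(r)$, on which $\rho(\mathbf{r})$ acts by $-q$. Thus $\det\rho(\mathbf{r})=-q$ and $(\rho(\mathbf{r})+q)(\rho(\mathbf{r})-1)=0$. The atoms generate $B$, so they meet every conjugacy class of braided reflections. Hence $\rho$ factors through $H$, with $u_{s,0}\mapsto 1$ and $u_{s,1}\mapsto -q$.
\end{proof}

\subsection{The kernel in rank $3$}

We now assume that $n=3$. We call $s\in[1,c]$ \emph{proper} if $s\neq 1,c$.

Let $Y$ be the normal form complex of $B^+$, as defined in \cite{BVN,CMW}. Its vertices are the cosets $[g]=g\langle\delta\rangle$ for $g\in B$. Its simplices are the sets $\{[g],[g\mathbf{s}_1],\dots,[g\mathbf{s}_k]\}$, where $s_1<\dots<s_k$ is a chain of proper elements. The group $B$ acts on $Y$ on the left. For every $g\in B$, the map $s\mapsto[g\mathbf{s}]$ identifies the order complex of the poset of proper elements with the link of $[g]$. The complex $Y$ is contractible, as it is for every Garside group \cite{CMW}.

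\begin{theorem}\label{theo:free}
If $n=3$, then $N=\Ker\,\rho$ is a free group.
\end{theorem}

\begin{proof}
For $g\in B$, write $\rho(g)=q^{a(g)}(A_g+qA'_g)$, where $A_g$ is a nonzero complex matrix and $A'_g$ has entries in $\C[q]$. We define the \emph{height} of $g$ as
$$h(g)=l(g)-3a(g).$$
Since $\det\rho(g)=(-q)^{l(g)}$, this is a nonnegative integer. Since $\rho(\delta)=qc$, we have $a(g\delta)=a(g)+1$ and $h(g\delta)=h(g)$. So $h$ is a function on the vertices of $Y$. It is $N$-invariant, because $\rho(g)$ determines both $l(g)$ and $a(g)$.

\smallskip
\emph{Heights of adjacent vertices.}
Let $s$ be proper. By \eqref{eq:rho} and Lemma~\ref{lem:linalg}(1), the matrix $\rho(\mathbf{s})$ has entries in $\C[q]$, and its value at $q=0$ is a projection onto $M(\bar s)$. The matrix $\rho(\mathbf{s}^{-1}\delta)$ also has entries in $\C[q]$. Hence
$$a(g)\leq a(g\mathbf{s})\leq a(g\delta)=a(g)+1 ,$$
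and $a(g\mathbf{s})=a(g)+1$ exactly when $M(\bar s)\subset\Ker\,A_g$. It follows that
\begin{equation}\label{eq:height}
h(g\mathbf{s})-h(g)=
\begin{cases}
l(s)-3<0 & \text{if } M(\bar s)\subset \Ker\,A_g,\\
l(s)>0 & \text{otherwise.}
\end{cases}
\end{equation}

In particular, the vertices of a simplex have pairwise distinct heights. An element of $N$ which stabilizes a simplex therefore fixes its vertices, so it is conjugate to a power $\delta^k$. Since $\rho(\delta^k)=q^kc^k$, we get $k=0$. Thus $N$ acts freely on $Y$, and $N\simeq\pi_1(N\backslash Y)$.

\smallskip
\emph{Descending links.}
The descending link of $[g]$ is the subcomplex of its link spanned by the vertices of smaller height. Let $U=\Ker\,A_g$, which has dimension at most $2$. By \eqref{eq:height}, the map $s\mapsto\bar s$ identifies the descending link with the order complex of
$$D=\{t\in[1,c]\ ;\ t\neq 1,\ M(t)\subset U\}.$$
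If $D$ has no element of length $2$, this complex is a finite set of points, possibly empty.

Otherwise, let $w\in D$ have length $2$, so that $M(w)=U$. Let $t\in D$. By Lemma~\ref{lem:linalg}(3), the map $w-t$ has rank $2-l(t)$. If $l(t)=2$, then $t=w$. If $l(t)=1$, then $t^{-1}w$ is an element of $W$ whose fixed space is a hyperplane, so it is a reflection and $t\leq w$. Thus $w$ is the greatest element of $D$, and the descending link is contractible.

\smallskip
\emph{Conclusion.}
Let $Y_k$ be the subcomplex of $Y$ spanned by the vertices of height at most $k$, so that $Y_{-1}=\emptyset$ and $Y=\bigcup_k Y_k$. No two vertices of height $k$ are adjacent. Hence, as in \cite{BB}, the space $N\backslash Y_k$ is obtained from $N\backslash Y_{k-1}$ by attaching one cone for each $N$-orbit of vertices of height $k$, the base of the cone being the descending link.

Attaching a cone along a contractible complex does not change the homotopy type. Attaching a cone along a finite set amounts to adding one vertex and finitely many edges. By induction on $k$, we obtain an increasing sequence of graphs $\Gamma_k$ together with homotopy equivalences $\Gamma_k\to N\backslash Y_k$, each extending the previous one. Passing to the union, we get $N\simeq\pi_1(\bigcup_k\Gamma_k)$, which is a free group.
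\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:introfree}]
By Proposition~\ref{prop:rho}, the kernel of $B\to H^{\times}$ is a subgroup of $N$, so it is free. For $k\geq 1$, let $C_k$ be the group of matrices in $\GL_3(\C[q^{\pm1}])$ which are congruent to $1$ modulo $(q-1)^k$. We have $[C_1,C_k]\subset C_{k+1}$ and $\bigcap_k C_k=1$, and $C_k/C_{k+1}$ embeds in the additive group of complex matrices. Hence $C_1$ is residually torsion-free nilpotent. Since $\rho$ specializes to $\pi$ at $q=1$, we have $N\subset P$ and $\rho(P)\subset C_1$. So $P$ is an extension of $\rho(P)$ by $N$, and both groups are locally indicable.
\end{proof}

\section{Groups of type $G(de,e,n)$}

In this section we check Theorem~\ref{theo:main} for the general series. If $de=1$, then $B=\Br_n$.

\subsection{Case where $d>1$}

The groups $W$ and $G(de,1,n)$ have the same reflecting hyperplanes, so $X/W$ is a covering of $X/G(de,1,n)$. The latter is the space of $n$-element subsets of $\C^{\times}$, whose fundamental group is a subgroup of $\Br_{n+1}$. Hence $B$ is left-orderable.

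\subsection{Case where $d=1$ and $e>1$}

Let $X'$ be the hyperplane complement of type $A_{n-1}$, inside the quotient of $\C^n$ by its diagonal. By \cite[Theorem 2]{ADR}, the map $X\to X'$ induced by $(y_1,\dots,y_n)\mapsto(y_1^e,\dots,y_n^e)$ is a fiber bundle whose fibers are smooth affine curves. The group $A$ of diagonal matrices of $W$ acts freely along the fibers, and $W/A\simeq\mathfrak{S}_n$ acts freely on $X'$. We get a fibration $X/W\to X'/\mathfrak{S}_n$ whose fibers are again smooth affine curves. Its base is aspherical, so the kernel of the induced morphism $B\to\Br_n$ is the fundamental group of a noncompact surface. This kernel is free, hence $B$ is left-orderable.

\section{Exceptional types}

We now go through the exceptional groups, in the notation of Shephard and Todd. We refer to \cite{LT} for their orders, degrees and reflection subgroups.

\subsection{Groups of rank $2$}

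The discriminant of $W$ is a weighted homogeneous polynomial on $V/W\simeq\C^2$. It therefore defines a fiber bundle $X/W\to\C^{\times}$, whose fibers are smooth affine curves. So $B$ is an extension of $\Z$ by a free group, and it is left-orderable.

\subsection{$W=E_6,E_7,E_8$}\label{sect:E}

Here $B$ is the Artin group of $W$, and $P$ is residually torsion-free nilpotent by \cite{M06}. In particular $P$ is left-orderable.

Take one annulus for each vertex of the Dynkin diagram, and plumb these annuli along the edges of the diagram. We get a compact connected oriented surface $\Sigma$ with nonempty boundary. The cores $a_i$ and $a_j$ meet transversally in one point if $i$ and $j$ are joined by an edge, and are disjoint otherwise. The Dehn twists along the $a_i$ thus satisfy the Artin relations. They define a morphism $\phi$ from $B$ to the mapping class group of $\Sigma$, which is left-orderable.

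Since the diagram is a tree, the classes of the $a_i$ form a basis of $H_1(\Sigma,\F_2)$. Let $Q$ be the root lattice. We identify $H_1(\Sigma,\F_2)$ with $Q/2Q$ by mapping $a_i$ to the simple root $\alpha_i$. The twist along $a_i$ maps $a_j$ to $a_j+a_i$ if $i$ and $j$ are joined, and fixes it otherwise. This is also the action of the simple reflection $s_i$ on $Q/2Q$. Hence every $w\in\pi(\Ker\,\phi)$ acts trivially on $Q/2Q$.

For such a $w$ and any root $\alpha$, both $w\alpha-\alpha$ and $w\alpha+\alpha$ lie in $2Q$. Their squared norms add up to $8$, whereas a nonzero vector of $2Q$ has squared norm at least $8$. So $w\alpha=\pm\alpha$. The sign is the same for two roots which are not orthogonal, hence $w=\pm1$. By Lemma~\ref{lem:lift}, the group $B$ is left-orderable.

\subsection{$W=H_3,F_4,H_4,G_{25},G_{26},G_{31},G_{32}$}

By \cite{CRI}, the Artin groups of types $H_3$, $F_4$ and $H_4$ embed in those of types $D_6$, $E_6$ and $E_8$, respectively. By \cite[Theorem 12.4]{BES}, the braid group of $G_{31}$ is the centralizer of a fourth root of the full twist in the Artin group of type $E_8$. By \cite{OS}, the braid groups of $G_{25}$, $G_{26}$ and $G_{32}$ are the Artin groups of types $A_3$, $B_3$ and $A_4$. All these groups are left-orderable by the previous cases, as $D_6=G(2,2,6)$ and $B_3=G(2,1,3)$.

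\subsection{$W=G_{24}$}

This group is well-generated of rank $3$ and has $21$ reflections, all of order $2$. By Theorem~\ref{theo:introfree}, the group $P$ is left-orderable. The degrees of $W$ are $4,6,14$, its center has order $2$, and $W/Z(W)\simeq\GL_3(\F_2)$.

The group $W$ contains a reflection subgroup $W_0$ of type $B_3$, which has index $7$. Let $f$ be a nonzero $W_0$-invariant quadratic form. It is not $W$-invariant, because $2$ is not a degree of $W$. Hence its orbit $\Omega$ has $7$ elements. The center acts trivially on $\Omega$. A transitive action of $\GL_3(\F_2)$ on $7$ points is its action on the points or on the lines of the Fano plane. It is faithful and $2$-transitive, and involutions act as products of two transpositions. Since
$$2\cdot 21=2\binom{7}{2},$$
Lemma~\ref{lem:resolvent} provides a morphism $\phi:B\to\Br_7$ with $\pi(\Ker\,\phi)\subset Z(W)$. By Lemma~\ref{lem:lift}, the group $B$ is left-orderable.

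\subsection{$W=G_{27}$}

This group is well-generated of rank $3$ and has $45$ reflections, all of order $2$. Again $P$ is left-orderable by Theorem~\ref{theo:introfree}. The degrees of $W$ are $6,12,30$, its center has order $6$, and $W/Z(W)\simeq\mathfrak{A}_6$.

The group $W$ contains a reflection subgroup $W_0$ of type $H_3$. The subgroup $W_0Z(W)$ has index $6$, and it is maximal because its image in $\mathfrak{A}_6$ is isomorphic to $\mathfrak{A}_5$. Let $f$ be a nonzero $W_0$-invariant quadratic form. Then $f^3$ is invariant under $W_0Z(W)$. If it were $W$-invariant, then $W$ would act on $f$ by a character of order dividing $3$. This character would be trivial since $W$ is generated by involutions, which is impossible since $2$ is not a degree of $W$.

Hence the orbit $\Omega$ of $f^3$ has $6$ elements. The simple group $W/Z(W)$ acts on it as the full alternating group. This action is $2$-transitive, and involutions act as products of two transpositions. Since
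$$2\cdot 45=6\binom{6}{2},$$
Lemma~\ref{lem:resolvent} provides a morphism $\phi:B\to\Br_6$ with $\pi(\Ker\,\phi)\subset Z(W)$. By Lemma~\ref{lem:lift}, the group $B$ is left-orderable.

This concludes the proof of Theorem~\ref{theo:main}.

\section{On the remaining exceptional types}\label{sect:remaining}

We do not know whether $B$, or even $P$, is left-orderable in types $G_{29}$, $G_{33}$ and $G_{34}$. The representation $\rho$ and the height function exist in every rank. However, from rank $4$ on, a descending link which is not a cone can have positive dimension, so the proof of Theorem~\ref{theo:free} breaks down. In types $G_{33}$ and $G_{34}$ we also lack a morphism $\phi$ as in Lemma~\ref{lem:lift}. In type $G_{29}$ the only missing ingredient is an order on $P$, as one sees by using the quotient $\hat B_0\to\widetilde B_0$ considered in \cite{GM}.

\begin{proposition}
Let $W=G_{29}$. Then $B$ is left-orderable if and only if $P$ is.
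\end{proposition}

\begin{proof}
Assume that $P$ is left-orderable. The group $W$ has degrees $4,8,12,20$ and $40$ reflections, all conjugate and of order $2$. It contains a reflection subgroup $W_0=G(4,4,4)$ of index $5$, which has $24$ reflections and two linearly independent invariants of degree $4$. Hence some quartic form has stabilizer $W_0$. On its orbit, each reflection has $5\cdot 24/40=3$ fixed points, so it acts as a transposition. Therefore $W$ acts on this orbit as $\mathfrak{S}_5$. Since $40=4\binom{5}{2}$, Lemma~\ref{lem:resolvent} provides a morphism $\phi:B\to\Br_5$ whose kernel lies in $\hat B_0=\pi^{-1}(W_0)$.

The group $W_0$ is its own normalizer, so $\widetilde B_0$ is simply the braid group $B_0$ of $W_0$. The morphism $\hat B_0\to B_0$ is induced by the inclusion of $X$ into the hyperplane complement of $W_0$. It is compatible with the projections onto $W_0$, so its kernel lies in $P$. Since $B_0$ is left-orderable by Theorem~\ref{theo:main}, so is $\hat B_0$. Hence $\Ker\,\phi$ and $B$ are left-orderable. The converse is clear.
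\end{proof}

\end{document}
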